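\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\cp}{\mathrm{cp}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\E}{\mathop{\mathrm{E}}}
\newcommand{\Hfam}{\mathcal{H}}
\newcommand{\vecX}{\mathbf{X}}
\newcommand{\vecZ}{\mathbf{Z}}
\newcommand{\tr}{^{\top}}
\newcommand{\wt}{\widetilde}

\title{Tight Bounds for Fooling Narrow Regular Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Braverman, Rao, Raz, and Yehudayoff (FOCS '10) showed that a seed of $O(\log n\log\log n)$ bits suffices to fool regular read-once branching programs of length $n$ and constant width. We give an explicit pseudorandom generator with seed length $O(\log n)$, which is optimal. The bound holds for width up to $(\log n)^{1-\gamma}$, where $\gamma>0$ is any constant, and for error $1/\polylog(n)$. For permutation programs in the same range, over an alphabet of any size $d$, we obtain the optimal seed length $O(\log n+\log d)$. This is below the known lower bounds for spectral analyses of the Impagliazzo--Nisan--Wigderson generator. One step of our proof uses the analysis of block-source hashing by Chung and Vadhan (RANDOM '08). Our construction uses a single hash function for every block at every level of a recursion, and pays for the description and the failure probability of that function only once.
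\end{abstract}

\section{Introduction}

A \emph{read-once branching program} of width $w$ scans $n$ input symbols from left to right while remembering one of $w$ states. A \emph{pseudorandom generator} stretches a short random seed into an input on which every program in a given class accepts with nearly the right probability. The classical constructions \cite{Nis92,INW94,NZ96} exploit the fact that a program forgets almost everything about the randomness it has just used. They rest on statements of this type:

\begin{quote}
\textbf{Seed-Recycling Theorems (informal):} \textit{Suppose a program of small width reads $K$ blocks, each computed from its own $s$-bit seed. Then the $K$ seeds can be derived from only $s+r$ random bits, with little change in the acceptance probability.}
\end{quote}

Applied recursively, such a statement produces $n$ bits from about $(r/\log K)\cdot\log n$ bits. We prove a recycling theorem with overhead $r=O(\log K)$ and error $1/\poly(K)$, for $s,w\le\poly(K)$, in which one hash function is chosen in advance for the whole recursion. It gives optimal seed length in two settings, which we describe first.

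\subsection{Applications of Seed Recycling}

\paragraph{Regular and Permutation Programs.}
A program is \emph{regular} if all states in a layer have the same number of incoming edges. It is a \emph{permutation program} if each input symbol permutes the states. These classes model random walks on regular directed graphs, and they were brought into the study of space-bounded derandomization for that reason \cite{RTV06}. They are also among the main classes for which Nisan's seed length $O(\log^2 n)$ has been improved \cite{BRRY14,BV10,KNP11,De11,Ste12,HPV21,CDG26}.

\paragraph{Unpredictability.}
Against unrestricted programs, one can ask for the weaker property that no output bit can be guessed from the preceding ones with advantage more than $\alpha$. The hybrid argument turns this into a generator with error $n\alpha$. Fefferman, Shaltiel, Umans, and Viola \cite{FSUV13} studied the consequences of avoiding the factor $n$. They showed that unpredictability itself is much cheaper to obtain by recycling than indistinguishability.

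\subsection{How Long a Seed is Required?}

In both settings $\Omega(\log n)$ bits are necessary, and the question is whether an explicit construction can match this. For regular programs, Braverman, Rao, Raz, and Yehudayoff \cite{BRRY14} showed that the generator of Impagliazzo, Nisan, and Wigderson (INW) \cite{INW94} has error $\eps$ with seed length
\begin{equation}\label{eq:brry}
O\bigl(\log n\cdot(\log\log n+\log(w/\eps))\bigr).
\end{equation}
To our knowledge, the $\log\log n$ term has not been removed since, even for general constant $w$ and constant $\eps$. See Hoza and Shalunov \cite{HS26} on the optimality of that analysis.

More is known for permutation programs over bits. Kouck\'y, Nimbhorkar, and Pudl\'ak \cite{KNP11}, De \cite{De11}, and Steinke \cite{Ste12} obtained $O(\log n\cdot\log(1/\eps))$ for constant width. Recently, Cohen, Doron, and Goldgraber \cite{CDG26} obtained $O(\log n\cdot\log(w/\eps))$ for every width. This matches a lower bound of Hoza, Pyne, and Vadhan \cite{HPV24} for \emph{spectral} analyses of INW, meaning those that use only the eigenvalues of the underlying expanders. Over an alphabet of size $d$, spectral analyses also need $\Omega(\log n\cdot\min\{\log d,\log\log n\})$ bits \cite{CDG26}.

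\begin{table}[t]
\centering\small
\begin{tabular}{|l|c|c|}
\hline
Setting & Earlier bound & This paper\\ \hline
Regular, binary & $\log n\cdot\log\log n$ \cite{BRRY14} & $\log n$\\ \hline
Permutation, binary & $\log n\cdot\log(w/\eps)$ \cite{CDG26} & $\log n$\\ \hline
Permutation, & $\log d+\log n\cdot\bigl(\log(w/\eps)+\min\{\log d,\log\log n\}\bigr)$ & $\log n+\log d$\\
alphabet size $d$ & \cite{HPV21,CDG26} & \\ \hline
Unpredictability, binary & $\log n\cdot\log\log n$ \cite{FSUV13} & $\log n$\\ \hline
\end{tabular}
\caption{Seed lengths of explicit generators, up to constant factors, for width $w\le(\log n)^{1-\gamma}$ and error (or prediction advantage) $\eps\ge 1/\polylog(n)$. Every entry in the last column is optimal. The earlier results also cover larger widths.}
\label{tbl:results}
\end{table}

\paragraph{Our Results.}
Table~\ref{tbl:results} lists our bounds. The main one is seed length $O(\log n)$ for regular programs of width at most $(\log n)^{1-\gamma}$ and error $1/\polylog(n)$ (Theorem~\ref{thm:regular}). Combined with \eqref{eq:brry}, it gives seed length $O(\log n\cdot\log(w/\eps))$ for regular programs of \emph{every} width and error (Corollary~\ref{cor:all}). So the bound of \cite{CDG26} extends from permutation programs to regular ones.

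In the same range of $w$ and $\eps$, we get unpredictability against all programs with seed length $O(\log n)$ (Theorem~\ref{thm:unpred}). We also fool permutation programs over any alphabet with seed length $O(\log n+\log d)$ (Theorem~\ref{thm:perm}), which goes below both spectral lower bounds above.

The theorems hold for smaller errors too, with seed lengths that we do not claim are optimal. For the widths above, they improve on \eqref{eq:brry} whenever $\log(1/\eps)\le(\log n)^{o(1)}$.

\paragraph{Techniques.}
The INW recursion has $\log n$ levels, and the analysis of \cite{BRRY14} adds up their errors. Each level therefore needs error below $1/\log n$. This costs $\log\log n$ bits and only doubles the output length. The analysis of \cite{CDG26} prevents the errors from adding up by running the program backwards, which uses the permutation property. We let the errors of the levels add up. Instead, we make $O(\log\log n)$ bits multiply the output length by $K=(\log n)^{\Omega(1)}$.

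Our approach resembles the work of Chung and Vadhan \cite{CV08}, who apply one hash function to all blocks of a source. Their idea is to account for the error of the entire sequence at once, through conditional collision probabilities, where earlier analyses paid block by block. We proceed in three steps.

First, we derive the $K$ seeds from one source, as Nisan and Zuckerman \cite{NZ96} do. Each seed has small collision probability conditioned on the state of the program, and we show that the Hellinger-distance lemma of \cite{CV08} applies under this weaker conditioning. Each block now needs only a short fresh symbol. (The square-root saving of that lemma affects only our constants. The asymptotic gain comes from the next two steps.)

Second, we shrink these symbols to $\log K$ bits, with hash functions shared by the $K$ blocks. The error in a single block is now far too large to sum. A second-moment bound on the whole product shows that the errors cancel. This step adapts the alphabet reduction of \cite{GMRTV12,GKM15}, and its analysis uses a decomposition of Forbes and Kelley \cite{FK18}.

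Third, the program that remains can be described with $o(\log n)$ bits. A hash function with an $O(\log n)$-bit description is then likely to be a generator of seed length $O(\log\log n)$ for \emph{all} such programs. This is a scaled-down form of derandomization with advice (cf.\ \cite{FoK06}). We cannot afford a new function at each level. But one function serves them all, even though the program seen at a level depends on how the function was used below it.

Recursions of large arity with alphabet reduction appear in \cite{Arm98,CW25,CW26}. The new ingredient here is to shrink the program until one reusable hash function can finish the job. To pass from recycling to our theorems we use the level-by-level view of unpredictability from \cite{FSUV13}, the weight argument of \cite{BRRY14}, and singular-value approximation \cite{APPSV23,CHLTW23}. We prove the versions that we need.

\section{Preliminaries}

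\paragraph{Notation.}
Logarithms are binary and $[m]=\{1,\dots,m\}$. We write $U$ for a uniform random variable whose range is clear from context, and $\Delta$ for statistical distance. The norm $\|\cdot\|$ is the Euclidean norm or the corresponding operator norm. Throughout, $n\ge4$. For $\eps\in(0,1)$ we put
\[
a(\eps)=1+\frac{\log(1/\eps)}{\log\log n},\qquad \mu(\eps)=a(\eps)\log(2a(\eps)).
\]
Thus $\mu(\eps)=O(1)$ when $\eps\ge1/\polylog(n)$. Also, $\mu(\eta)=O(\mu(\eps))$ whenever $1/\eta\le((\log n)/\eps)^{O(1)}$.

\paragraph{Branching Programs.}
Unless stated otherwise, alphabets have the form $\Sigma=\zo^b$, and $d=2^b$.

\begin{definition}[Programs]
A \emph{program} $f$ of length $n$ and width $w$ over $\Sigma$ consists of a start state $S_0\in[w]$, transition functions $t_1,\dots,t_n:[w]\times\Sigma\to[w]$, and a set of accepting states. On input $x\in\Sigma^n$ it visits the states $S_i=t_i(S_{i-1},x_i)$. The value $f(x)\in\zo$ indicates whether $S_n$ is accepting.
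\end{definition}

Let $A_i(x)$ be the $0/1$ matrix whose $(\sigma,\sigma')$ entry is $1$ when $t_i(\sigma,x)=\sigma'$, and let $M_i=\E[A_i(U)]$. If $e$ and $v$ are the indicator vectors of the start state and the accepting set, then $f(x)=e\tr A_1(x_1)\cdots A_n(x_n)v$. The program is \emph{regular} if every $M_i$ is doubly stochastic. It is a \emph{permutation program} if every $A_i(x)$ is a permutation matrix.

A random variable $\vecX$ over $\Sigma^n$ \emph{$\eps$-fools} $f$ if $|\E f(\vecX)-\E f(U)|\le\eps$. If $\vecX$ fools all programs of width $w$, it also fools those whose transitions toss private coins, since we may fix the coins. A generator $G$ has a property of this kind if $G(U)$ has it. We call $G$ \emph{explicit} if it is computable in time polynomial in its seed and output lengths, and in space linear in its seed length.

\begin{definition}[Unpredictability]
A \emph{centered test} is a function $\psi:[w]\times\Sigma\to[-1,1]$ with $\E\psi(\sigma,U)=0$ for every $\sigma$. A random variable $\vecX$ over $\Sigma^n$ is \emph{$\alpha$-unpredictable for width $w$} if $|\E\psi(S_{i-1},X_i)|\le\alpha$ for every program of width $w$ run on $\vecX$, every $i\in[n]$, and every centered test $\psi$.
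\end{definition}

For bits, this says that the current state does not allow a guess of the next bit that is correct with probability above $(1+\alpha)/2$.

\paragraph{Hash Families and Small Bias.}
A random function from $\zo^m$ to $\zo^{m'}$ is \emph{$q$-wise independent} if its values on any set of at most $q$ points are independent and uniform. Polynomials over a binary field give such a function from a uniform description of $O(q\cdot\max\{m,m'\})$ bits. It can be evaluated in polynomial time and linear space.

Let $\chi_\xi(x)=(-1)^{\langle\xi,x\rangle}$. A random string $C$ is \emph{$\lambda$-biased} if $|\E\chi_\xi(C)|\le\lambda$ for all $\xi\ne0$. For every $m$ and $\lambda\le1/2$ there is a map $B:\zo^c\to\zo^m$ with $c=O(\log(m/\lambda))$ such that $B(U)$ is $\lambda$-biased \cite{AGHP92}. Each of its output bits is computable in time $\poly(c)$ and space $O(c)$.

\paragraph{Conditional Collision Probability.}
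As in \cite{CV08}, we let $\cp(X)=\sum_x\Pr[X=x]^2$ and $\cp(X|S)=\E_{\sigma\leftarrow S}[\cp(X|_{S=\sigma})]$. Chung and Vadhan prove the next lemma by bounding the Hellinger closeness of the sequence to uniform from below by $(1+\delta)^{-K/2}$.

\begin{lemma}[{\cite[Section 3.3]{CV08}}]\label{lem:cv}
Let $\vecZ=(Z_1,\dots,Z_K)$ be distributed over $\Sigma^K$, with $\cp(Z_j|Z_{<j})\le(1+\delta)/|\Sigma|$ for every $j$. Then $\Delta(\vecZ,U)\le\sqrt{K\delta}$.
\end{lemma}

Our sequences have too little entropy to satisfy this hypothesis. To fool one program, however, it is enough to condition on its state.

\begin{lemma}\label{lem:state}
Let $f$ be a program of length $K$ that visits the states $S_0,\dots,S_K$ on a random input $\vecZ$. If $\cp(Z_j|S_{j-1})\le(1+\delta)/|\Sigma|$ for every $j$, then $\vecZ$ fools $f$ with error $\sqrt{K\delta}$.
\end{lemma}

\begin{proof}
Generate $\vecZ'$ one symbol at a time. If $f$ has reached the state $\sigma$ on $Z'_{<j}$, draw $Z'_j$ from the distribution of $Z_j|_{S_{j-1}=\sigma}$. Let $S'_j$ be the states visited on $\vecZ'$. By induction on $j$, the pair $(S'_{j-1},Z'_j)$ is distributed as $(S_{j-1},Z_j)$, and so $S'_j$ is distributed as $S_j$. Hence $\E f(\vecZ')=\E f(\vecZ)$ and $\cp(Z'_j|Z'_{<j})=\cp(Z_j|S_{j-1})$. Now apply Lemma~\ref{lem:cv} to $\vecZ'$.
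\end{proof}

\section{Positive Results: How Long a Seed is Sufficient?}

We begin with the recycling theorem. We then build one generator from it, and analyze that generator for each of the three applications.

\subsection{Recycling a Seed Using One Hash Function}

To recycle a seed over $K$ blocks with error $\eta$, the INW construction uses overhead $O(\log K\cdot\log(Kw/\eta))$. The next theorem removes the factor $\log K$ when $w$, $s$, and $1/\eta$ are polynomial in $K$, since we may then take $L=O(\log K)$.

\begin{theorem}\label{thm:recycle}
Let $K=2^k$ with $k\ge1$, let $w\ge2$ and $\eta\in(0,1/2)$, and let $L\ge\log(Kw/\eta)$ be an integer. There are an integer $r=O(L\log(2L/k))$, a hash family $\Hfam$ indexed by strings of $O(wK^3L\log w)$ bits, and maps
\[
R^h_s:\zo^{s+r}\to(\zo^s)^K\qquad(h\in\Hfam,\ \ s\ge1,\ \ Kws/\eta\le2^L)
\]
with the following property. At least a $1-\eta$ fraction of $h\in\Hfam$ are \emph{good}, in that for every such $s$ the sequence $\vecZ=R^h_s(U)$ satisfies:
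\begin{enumerate}
\item $\vecZ$ fools every program of length $K$ and width $w$ over $\zo^s$ with error $3\eta$.
\item Each $Z_j$ is uniform. For $i\ne j$ and all real functions $\phi,\phi'$ with $\E\phi(U)^2\le1$ and $\E\phi'(U)^2\le1$, the covariance of $\phi(Z_i)$ and $\phi'(Z_j)$ is at most $\eta$ in absolute value.
\end{enumerate}
Each block of $R^h_s$ is computable in time polynomial, and space linear, in $s+r$ plus the length of the description of $h$.
\end{theorem}

The second property is needed only in Section~\ref{sec:perm}. The first follows from three lemmas, one for each step described in the introduction. The first lemma is the Nisan--Zuckerman construction \cite{NZ96}, with a small-bias shift as the extractor (cf.\ \cite{GW97}).

\begin{lemma}\label{lem:source}
Let $B:\zo^c\to\zo^s$ be such that $B(U)$ is $\lambda$-biased. Let $V\in\zo^s$ and $Y_1,\dots,Y_K\in\zo^c$ be independent and uniform. Then the sequence $Z_j=V\oplus B(Y_j)$ fools every program of length $K$ and width $w$ with error $\lambda\sqrt{Kw}$.
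\end{lemma}

\begin{proof}
Fix a program and an index $j$, and write $S=S_{j-1}$. Summing over the states of positive probability,
\[
\cp(V|S)=\sum_\sigma\sum_x\frac{\Pr[V=x,S=\sigma]^2}{\Pr[S=\sigma]}
\le\sum_\sigma\max_x\Pr[V=x,S=\sigma]\le w2^{-s}.
\]
For any $V'$ independent of $Y_j$, Parseval's identity gives
\[
2^s\cp(V'\oplus B(Y_j))=\sum_\xi\bigl(\E\chi_\xi(V')\bigr)^2\bigl(\E\chi_\xi(B(Y_j))\bigr)^2\le1+\lambda^2\,2^s\cp(V').
\]
Since $Y_j$ is independent of $(V,S)$, we can take $V'=V|_{S=\sigma}$ and average over $\sigma$. This yields $\cp(Z_j|S)\le(1+\lambda^2w)/2^s$, and Lemma~\ref{lem:state} applies.
\end{proof}

Once $V$ is fixed, we are left with a program over $\zo^c$. In our application this alphabet has more than $\log n$ letters, which is too many for the third step. The next lemma passes to a smaller alphabet $\Gamma$. A block-by-block estimate would give error of order $|\Gamma|^{-1/2}$ at best, whereas the sequence as a whole achieves any power of this quantity.

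\begin{lemma}\label{lem:alphabet}
Let $q\ge1$, let $g:[K]\times\Gamma\to\Sigma$ be $2q$-wise independent, and let $Y_1,\dots,Y_K$ be uniform in $\Gamma$, independent of each other and of $g$. Then $(g(1,Y_1),\dots,g(K,Y_K))$ fools every program of length $K$ and width $w$ over $\Sigma$ with error $K\sqrt w\cdot|\Gamma|^{-q/2}$.
\end{lemma}

When only $K$ letters remain, a single function handles all programs.

\begin{lemma}\label{lem:all}
Let $K=2^k\ge2$, $w\ge2$, and $\eta\in(0,1/2)$. Put $N=2wK^2\lceil\log w\rceil$ and $p=\lceil\log(4N/\eta^4)\rceil$, and let $H:\zo^p\to(\zo^k)^K$ be $N$-wise independent. With probability at least $1-\eta$ over $h\leftarrow H$, the distribution $h(U)$ fools every program of length $K$ and width $w$ over $\zo^k$ with error $\eta$.
\end{lemma}

We deduce the theorem before proving these two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:recycle}]
Take $\Hfam$ from Lemma~\ref{lem:all}. We have $p=O(L)$, so a member is described by $O(N\max\{p,kK\})=O(wK^3L\log w)$ bits. We will show that every $h$ satisfying the conclusion of that lemma is good.

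Let $B:\zo^{c_0}\to\zo^s$ have bias $\eta/\sqrt{Kw}$. By adding unused input bits, we may assume that $c_0=2^mk=O(L)$ for an integer $m\ge0$. Then $m=O(\log(2L/k))$. For $i\in[m]$, put $c_i=c_0/2^i$ and $q_i=\lceil2(L+i)/c_i\rceil$. The input of $R^h_s$ specifies the following independent objects:
\begin{itemize}
\item a uniform $V\in\zo^s$ and a uniform $\rho\in\zo^p$;
\item for each $i\in[m]$, a $2q_i$-wise independent function $g_i:[K]\times\zo^{c_i}\to\zo^{c_{i-1}}$;
\item an $\eta$-biased string $(C_1,\dots,C_K)$ of $Ks$ bits.
\end{itemize}
Writing $g_{i,j}=g_i(j,\cdot)$, the output is
\[
Z_j=V\oplus B\bigl(g_{1,j}\circ\cdots\circ g_{m,j}(h(\rho)_j)\bigr)\oplus C_j .
\]
Since $c_i\ge k$, the function $g_i$ costs $O(q_ic_i)=O(L+i+c_i)=O(L)$ bits. The strings $\rho$ and $(C_j)$ also cost $O(L)$ bits. So the overhead is $O(L\log(2L/k))$, and we pad it to a value $r$ that does not depend on $s$. The time and space bounds follow from those of the components.

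For the first property, fix $(C_j)$ and absorb it into the program. For fixed $V,g_1,\dots,g_m$, the program becomes one of width $w$ reading $h(\rho)$. Replacing $h(\rho)$ by a uniform sequence therefore changes the acceptance probability by at most $\eta$.

Next, for $i=m,\dots,1$ in turn, fix $V,g_1,\dots,g_{i-1}$ and replace the $K$ outputs of $g_i$ by independent uniform strings. By Lemma~\ref{lem:alphabet}, this changes the acceptance probability by at most
\[
K\sqrt w\cdot2^{-c_iq_i/2}\le K\sqrt w\cdot2^{-L-i}\le\eta2^{-i}.
\]
We arrive at the distribution of Lemma~\ref{lem:source}, whose error is $\eta$. The total is at most $3\eta$.

For the second property, note that $V$ is uniform and independent of everything else. Hence $Z_i$ is uniform and independent of $Z_i\oplus Z_j$. The latter is the XOR of the $\eta$-biased string $C_i\oplus C_j$ with an independent string, so it is $\eta$-biased. The covariance equals $\sum_{\xi\ne0}\widehat\phi(\xi)\widehat{\phi'}(\xi)\E\chi_\xi(Z_i\oplus Z_j)$, and Cauchy--Schwarz bounds it by $\eta$.
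\end{proof}

To prove Lemma~\ref{lem:alphabet}, we expand the product of transition matrices in the errors of the blocks. Terms of low degree have mean zero. We group the others as in \cite{FK18} and bound them by orthogonality.

\begin{proof}[Proof of Lemma~\ref{lem:alphabet}]
Let $\wt M_j=\E_{y\in\Gamma}A_j(g(j,y))$ and $E_j=\wt M_j-M_j$. Given $g$, the acceptance probability is $e\tr\wt M_1\cdots\wt M_Kv$. For $J\subseteq\{j,\dots,K\}$, let $P_{j,J}$ be the vector obtained from $M_j\cdots M_Kv$ by replacing $M_i$ with $E_i$ for each $i\in J$. Then
\[
e\tr\wt M_1\cdots\wt M_Kv=\sum_{J\subseteq[K]}e\tr P_{1,J}.
\]
The term $J=\emptyset$ is the true acceptance probability. If $1\le|J|<q$, then $P_{1,J}$ is an average of products, each containing $|J|$ independent factors $A_i(g(i,y_i))-M_i$ of mean zero. So its expectation is zero.

Group the remaining sets $J$ by their $q$-th largest element $j$, and sum over the choices of $J\cap[j-1]$. Their total contribution is
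\[
\sum_{j=1}^Ke\tr\wt M_1\cdots\wt M_{j-1}Q_j,
\qquad\text{where}\quad Q_j=\sum_{|J|=q,\ \min J=j}P_{j,J}.
\]
For every $g$, the row vector $e\tr\wt M_1\cdots\wt M_{j-1}$ is a probability distribution. The error is therefore at most $\sum_j\E\|Q_j\|$, and it suffices to show that $\E[Q_j(\sigma)^2]\le|\Gamma|^{-q}$ for each $j$ and each state $\sigma$.

The square $Q_j(\sigma)^2$ is a sum of terms that each depend on at most $2q$ values of $g$. We may thus compute its mean for a fully random $g$. For $J\subseteq\{j,\dots,K\}$, let $f_J((z_i)_{i\in J})$ be the $\sigma$-th entry of $M_j\cdots M_Kv$ after replacing $M_i$ with $A_i(z_i)-M_i$ for each $i\in J$. The function $f_J$ has mean zero in each of its variables, so these functions are orthogonal. Their sum is the $\sigma$-th entry of $A_j(z_j)\cdots A_K(z_K)v$, which lies in $\zo$. Hence $\sum_J\E[f_J^2]\le1$. Now
\[
Q_j(\sigma)=|\Gamma|^{-q}\sum_{|J|=q,\ \min J=j}\ \sum_{y\in\Gamma^J}f_J\bigl((g(i,y_i))_{i\in J}\bigr).
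\]
The summands for two distinct pairs $(J,y)$ are uncorrelated, because some point $(i,y_i)$ occurs in only one of them. It follows that $\E[Q_j(\sigma)^2]\le|\Gamma|^{-q}\sum_J\E[f_J^2]\le|\Gamma|^{-q}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:all}]
There are at most $w\cdot2^w\cdot w^{wK^2}\le2^N$ programs. Fix one of them, $f$, put $P=2^p$, and let $F=\sum_{\rho}(f(H(\rho))-\E f(U))$. We use the usual moment bound (cf.\ \cite{BR94}). The number $N$ is even, and $\E[F^N]$ is the same as for a fully random function. In that case Hoeffding's inequality gives $\Pr[|F|\ge x]\le2\exp(-2x^2/P)$. Integrating,
\[
\E[F^N]\le2\,(N/2)!\,(P/2)^{N/2}\le(NP)^{N/2}.
\]
By Markov's inequality, $\Pr[|F|>\eta P]\le(N/(\eta^2P))^{N/2}\le(\eta/2)^N$. Summing over all programs gives failure probability at most $\eta^N\le\eta$.
\end{proof}

\subsection{Unpredictability for Arbitrary Programs}

From now on $\gamma\in(0,1)$ is a constant, and hidden constants may depend on it. Fefferman et al.\ \cite{FSUV13} achieve advantage $1/\log n$ against polylogarithmic width with $O(\log n\log\log n)$ bits. For width $(\log n)^{1-\gamma}$, we remove the factor $\log\log n$.

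\begin{theorem}\label{thm:unpred}
For all $n$, $b$, $2\le w\le(\log n)^{1-\gamma}$, and $\alpha\in(0,1/2)$, there is an explicit generator with output in $(\zo^b)^n$ that is $\alpha$-unpredictable for width $w$ and has seed length $O(b+\mu(\alpha)\log n)$.
\end{theorem}

\paragraph{The Generator.}
The parameters are $n$, $b$, a width $2\le w\le2(\log n)^{1-\gamma}$, and an accuracy $\eta\in(0,1/2)$. Put
\[
k=\lfloor(\gamma/4)\log\log n\rfloor,\qquad K=2^k,\qquad T=\lceil(\log n)/k\rceil.
\]
If $k=0$, then $n$ is bounded by a constant, and a uniform output satisfies all our theorems. So assume $k\ge1$.

In Theorem~\ref{thm:recycle} we have $r=O(L^2)$. Hence there is an absolute constant $L_0$ such that $1+r\le2^{L/2}$ whenever $L\ge L_0$. Apply the theorem with
\[
L=\max\bigl\{L_0,\lceil2\log(KwbT/\eta)\rceil\bigr\},
\]
and put $s_\ell=b+\ell r$. For $\ell\le T$ we have $s_\ell\le bT(1+r)$, so $Kws_\ell/\eta\le2^L$ as the theorem requires.

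For $h\in\Hfam$, define $G^h_\ell:\zo^{s_\ell}\to\Sigma^{K^\ell}$ by $G^h_0(z)=z$ and
\[
G^h_\ell(z)=\bigl(G^h_{\ell-1}(z_1),\dots,G^h_{\ell-1}(z_K)\bigr),
\qquad\text{where }(z_1,\dots,z_K)=R^h_{s_{\ell-1}}(z).
\]
The generator $G$ takes the seed $(h,z)$ and outputs the first $n$ symbols of $G^h_T(z)$. In the analysis we extend programs to length $K^T$ with identity transitions. The following count is carried out in Appendix~\ref{app:seed}.

\begin{lemma}\label{lem:seed}
The generator $G$ is explicit and has seed length $O(b+\mu(\eta)\log n)$.
\end{lemma}

The recursion tree has far more than $1/\eta$ nodes, so we cannot pay $\eta$ at each. As in \cite{FSUV13}, a prediction concerns one position, and we pay only for the ancestors of that position.

\begin{proof}[Proof of Theorem~\ref{thm:unpred}]
Use $G$ with $\eta=\alpha/(7T)$. Lemma~\ref{lem:seed} gives the seed length. Fix a good $h$. We show by induction that $G^h_\ell(U)$ is $6\eta\ell$-unpredictable for width $w$. For $\ell=0$ the output is a single uniform symbol, and the claim holds.

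For $\ell\ge1$, fix a program, a position $i$, and a centered test $\psi$. Suppose that $i$ lies in the $j$-th of the $K$ blocks. Let $F(z_1,\dots,z_K)$ be the value of $\psi(S_{i-1},x_i)$ on the input $x=(G^h_{\ell-1}(z_1),\dots,G^h_{\ell-1}(z_K))$.

Then $(1+F)/2$ is the acceptance probability of the following program of length $K$ and width $w$ with private coins. Its first $j-1$ steps each simulate the given program on one block. Step $j$ computes $F$ from the current state and $z_j$, and moves to state $1$ with probability $(1+F)/2$ and to state $2$ otherwise. Later steps keep the state, and only state $1$ accepts. By Theorem~\ref{thm:recycle},
\[
\bigl|\E F(R^h_{s_{\ell-1}}(U))-\E F(U)\bigr|\le6\eta.
\]
To bound $\E F(U)$, condition on $z_1,\dots,z_{j-1}$. This fixes the state at the start of block $j$ and leaves $z_j$ uniform. The induction hypothesis then gives $|\E F(U)|\le6\eta(\ell-1)$, which completes the step.

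Finally, $h$ fails to be good with probability at most $\eta$. This one event covers all nodes at all levels. So $G(U)$ is unpredictable with advantage $6\eta T+\eta\le\alpha$.
\end{proof}

\subsection{Fooling Regular Programs}

We now come to our main result.

\begin{theorem}\label{thm:regular}
For all $n$, $d=2^b$, $2\le w\le(\log n)^{1-\gamma}$, and $\eps\in(0,1/2)$, there is an explicit generator with seed length $O(\mu(\eps/d)\log n)$ that $\eps$-fools every regular program of length $n$ and width $w$ over $\zo^b$. In particular, if $d/\eps\le\polylog(n)$, then the seed length is $O(\log n)$.
\end{theorem}

The hybrid argument loses a factor $n$ in passing from unpredictability to fooling. For regular programs the loss does not depend on $n$, because the total influence of the steps on the outcome is bounded. This is the weight argument of \cite{BRRY14}, which we phrase in terms of collisions between two independent runs. A state is \emph{reachable at time $i$} if it equals $S_i$ on some input.

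\begin{lemma}\label{lem:weight}
Let $f$ be a program of length $n$ and width $w$ over an alphabet of size $d$, and let $\beta>0$. Suppose there are distributions $\pi_0,\dots,\pi_n$ on $[w]$ such that $\pi_i\tr=\pi_{i-1}\tr M_i$, and $\pi_i(\sigma)\ge\beta$ for each $\sigma$ reachable at time $i$. If $\vecX$ is $\alpha$-unpredictable for width $w$, then $\vecX$ fools $f$ with error $\alpha d/\beta^2$.
\end{lemma}

\begin{proof}
Let $v_i=M_{i+1}\cdots M_nv$, so that $v_i(\sigma)$ is the probability of acceptance from state $\sigma$ at time $i$. Define
\[
\psi_i(\sigma,x)=v_i(t_i(\sigma,x))-v_{i-1}(\sigma)
\]
when $\sigma$ is reachable at time $i-1$, and $\psi_i(\sigma,x)=0$ otherwise. Let $\omega_i=\max_{\sigma,x}|\psi_i(\sigma,x)|$. Then $\psi_i$ is $\omega_i$ times a centered test. By telescoping,
\[
|\E f(\vecX)-\E f(U)|=\Bigl|\sum_{i=1}^n\E\psi_i(S_{i-1},X_i)\Bigr|\le\alpha\sum_{i=1}^n\omega_i.
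\]

To bound the last sum, take two independent runs $(P_i)$ and $(P'_i)$ of the program on uniform inputs, each started from $\pi_0$. Put $\Phi_i=\E|v_i(P_i)-v_i(P'_i)|\in[0,1]$. Condition on $(P_{i-1},P'_{i-1})=(\sigma,\sigma')$. By Jensen's inequality, the conditional mean of $|v_i(P_i)-v_i(P'_i)|$ is at least $|v_{i-1}(\sigma)-v_{i-1}(\sigma')|$. When $\sigma=\sigma'$, that quantity is zero, and Jensen's inequality applied to the second run alone gives the better lower bound $\E|\psi_i(\sigma,U)|$. Therefore
\[
\Phi_i-\Phi_{i-1}\ge\sum_\sigma\pi_{i-1}(\sigma)^2\,\E|\psi_i(\sigma,U)|\ge\beta^2\omega_i/d.
\]
Summing over $i$ gives $\sum_i\omega_i\le d/\beta^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
For a regular program, Lemma~\ref{lem:weight} applies with every $\pi_i$ uniform and $\beta=1/w$. Use Theorem~\ref{thm:unpred} with $\alpha=\eps/(dw^2)$. We have $\mu(\alpha)=O(\mu(\eps/d))$ and $b\le a(\eps/d)\log\log n$, so the seed length is as claimed.
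\end{proof}

\begin{corollary}\label{cor:all}
For all $n$, $w\ge2$, and $\eps\in(0,1/2)$, there is an explicit generator with seed length $O(\log n\cdot\log(w/\eps))$ that $\eps$-fools every regular program of length $n$ and width $w$ over $\zo$.
\end{corollary}

\begin{proof}
If $w/\eps\le\sqrt{\log n}$, use Theorem~\ref{thm:regular} with $\gamma=1/2$. Otherwise $\log\log n\le2\log(w/\eps)$, and the generator of \cite{BRRY14}, with seed length \eqref{eq:brry}, suffices.
\end{proof}

Braverman et al.\ also treat non-regular programs in which a uniform input visits every reachable state with probability at least $\beta$. Lemma~\ref{lem:weight} covers these, with $\pi_i$ the distribution of $S_i$. So they too are fooled with seed length $O(\log n)$ when $w\le(\log n)^{1-\gamma}$ and $d/(\beta\eps)\le\polylog(n)$.

\subsection{Fooling Permutation Programs over Large Alphabets}\label{sec:perm}

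Lemma~\ref{lem:weight} loses a factor $d$, since a step may be influential only on rare symbols. For permutation programs, the same generator avoids this loss.

\begin{theorem}\label{thm:perm}
For all $n$, $d\ge2$, $2\le w\le(\log n)^{1-\gamma}$, and $\eps\in(0,1/2)$, there is an explicit generator with seed length $O(\log d+\mu(\eps)\log n)$ that $\eps$-fools every permutation program of length $n$ and width $w$ over $[d]$. In particular, if $\eps\ge1/\polylog(n)$, then the seed length is $O(\log n+\log d)$.
\end{theorem}

We charge the error of a block to the amount of mixing that takes place in it. For a doubly stochastic matrix $W$, let
\[
D(W,v)=\|v\|^2-\|Wv\|^2\ge0.
\]
When $u$ is a distribution on states, $D(W\tr,u)$ is the drop in its collision probability after one step of $W$. For doubly stochastic $W$ and $\wt W$, write $\wt W\approx_\tau W$ if
\[
|u\tr(\wt W-W)v|\le\tau\sqrt{D(W\tr,u)\,D(W,v)}\qquad\text{for all real vectors }u,v.
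\]
Up to normalization, this is the singular-value approximation of \cite{APPSV23}. Related analyses of INW appear in \cite{HPV21,CHLTW23}. We need two rules of a standard kind, proved in Appendix~\ref{app:rules}.

\begin{lemma}\label{lem:rules}
The following hold for doubly stochastic matrices.
\begin{enumerate}
\item If $\wt W_j\approx_\tau W_j$ for all $j\in[K]$, then $\wt W_1\cdots\wt W_K\approx_{\tau+K\tau^2}W_1\cdots W_K$.
\item If $\widehat W\approx_\kappa\wt W$ and $\wt W\approx_\tau W$, then $\widehat W\approx_{\tau+\kappa(1+2\tau)}W$.
\end{enumerate}
\end{lemma}

The obstacle is that Theorem~\ref{thm:recycle} gives additive error, while $D$ can be arbitrarily small. The next lemma overcomes it by using the covariance bound for rare symbols and the additive bound for the rest.

\begin{lemma}\label{lem:relative}
Let $\vecZ$ satisfy both properties in Theorem~\ref{thm:recycle} for width $w+1$, where $w\eta\le1$. Let $A_j(z)$ be $w\times w$ permutation matrices, and let $W_j=\E A_j(U)$. Then
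\[
\E[A_1(Z_1)\cdots A_K(Z_K)]\approx_\kappa W_1\cdots W_K\qquad\text{for }\kappa=17K(w\eta)^{1/3}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
First let $d=2^b$. Put $\kappa=\eps/(9KT^2\sqrt w)$, and use $G$ with width $w+1$ and $\eta=(\kappa/(17K))^3/w$. Since $1/\eta\le((\log n)/\eps)^{O(1)}$, Lemma~\ref{lem:seed} gives the seed length.

Fix a good $h$. Consider a permutation program of length $K^\ell$. Let $W$ be its average transition matrix on a uniform input, and $\widehat W$ its average transition matrix on $G^h_\ell(U)$. We claim that $\widehat W\approx_{3\kappa\ell}W$ for $\ell\le T$. For $\ell=0$ the two matrices are equal.

For $\ell\ge1$, let $\wt W$ be the average transition matrix when the $K$ blocks are independent samples of $G^h_{\ell-1}(U)$. We have $K(3\kappa T)^2\le\kappa$. So the induction hypothesis and the first rule give $\wt W\approx_\tau W$, with $\tau=3\kappa(\ell-1)+\kappa\le1/2$. Lemma~\ref{lem:relative} gives $\widehat W\approx_\kappa\wt W$. The second rule now yields the claim, since $\tau+2\kappa=3\kappa\ell$.

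Apply the claim with $\ell=T$ to the vectors $e$ and $v$, whose norms are at most $1$ and $\sqrt w$. Including the probability that $h$ is not good, the error is at most $3\kappa T\sqrt w+\eta\le\eps$.

For general $d$, take $b=\lceil\log(2nd/\eps)\rceil$ and reduce each symbol modulo $d$. This turns the given program into a permutation program over $\zo^b$ whose acceptance probability differs by at most $nd/2^b\le\eps/2$. Fool that program with error $\eps/2$, and note that $b=O(\log d+\mu(\eps)\log n)$.
\end{proof}

Both lemmas use one expansion. Let $W=W_1\cdots W_K$ be a product of doubly stochastic matrices, and fix vectors $u,v$. Put $u_j=(W_1\cdots W_{j-1})\tr u$ and $v_j=W_{j+1}\cdots W_Kv$. For any matrices $N_j=W_j+E_j$, grouping terms by the first and the last occurrence of a factor $E$ gives
\begin{equation}\label{eq:expand}
u\tr(N_1\cdots N_K-W)v=\sum_ju_j\tr E_jv_j+\sum_{i<j}u_i\tr E_i\,N_{i+1}\cdots N_{j-1}\,E_jv_j.
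\end{equation}
Let $x_j=\sqrt{D(W_j\tr,u_j)}$, $y_j=\sqrt{D(W_j,v_j)}$, and $\Lambda=\sqrt{D(W\tr,u)D(W,v)}$. The sums $\sum_jx_j^2$ and $\sum_jy_j^2$ telescope to $D(W\tr,u)$ and $D(W,v)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:sums}
\sum_jx_jy_j\le\Lambda,\qquad\sum_{i<j}x_iy_j\le K\Lambda.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:relative}]
Apply \eqref{eq:expand} with $N_j=A_j(Z_j)$ and take expectations. The first sum vanishes because each $Z_j$ is uniform. Fix $i<j$, and let
\[
\phi(z)=(A_i(z)-W_i)\tr u_i,\qquad\zeta(z)=(A_j(z)-W_j)v_j,\qquad\Pi=N_{i+1}\cdots N_{j-1}.
\]
The vectors $\phi(U)$ and $\zeta(U)$ have mean zero. Permutation matrices preserve norms, so $\E\|\phi(U)\|^2=x_i^2$ and $\E\|\zeta(U)\|^2=y_j^2$. Put $\theta=(w\eta)^{-1/3}\ge1$. By \eqref{eq:sums}, it suffices to prove
\[
\bigl|\E[\phi(Z_i)\tr\Pi\,\zeta(Z_j)]\bigr|\le17x_iy_j/\theta.
\]
This is trivial if $x_iy_j=0$. Otherwise we rescale $\phi$ and $\zeta$ so that $x_i=y_j=1$.

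Write $\phi=\phi_0+\phi_1$, where $\phi_0(z)=\phi(z)$ if $\|\phi(z)\|\le\theta$ and $\phi_0(z)=0$ otherwise. Split $\zeta$ in the same way. Then $\E\|\phi_1\|\le1/\theta$ and $\E\|\zeta_1\|\le1/\theta$. Applying the covariance bound to the norms of these vectors,
\[
\E\bigl|\phi\tr\Pi\zeta-\phi_0\tr\Pi\zeta_0\bigr|
\le\E\bigl[\|\phi_1(Z_i)\|\,\|\zeta(Z_j)\|\bigr]+\E\bigl[\|\phi_0(Z_i)\|\,\|\zeta_1(Z_j)\|\bigr]
\le2/\theta+2\eta.
\]

It remains to bound the mean of $\phi_0\tr\Pi\zeta_0=\sum_\sigma\phi_0(Z_i)_\sigma\,\zeta_0(Z_j)_{\Pi(\sigma)}$, where $\Pi(\sigma)$ is the state to which $\Pi$ sends $\sigma$. If the blocks were independent, this mean would be at most
\[
\|\E\phi_0\|\,\|\E\zeta_0\|=\|\E\phi_1\|\,\|\E\zeta_1\|\le1/\theta^2
\]
in absolute value. To compare with that case, split both factors of each summand into positive and negative parts. Each of the resulting $4w$ terms is $\pm\theta^2$ times the acceptance probability of a program of width $w+1$ with private coins. At step $i$, this program enters $\sigma$ with probability $\phi_0(Z_i)_\sigma^{\pm}/\theta$, and otherwise enters an absorbing rejecting state. It then follows the permutations. At step $j$, from a state $\sigma'\in[w]$, it survives with probability $\zeta_0(Z_j)_{\sigma'}^{\pm}/\theta$, and it accepts if it survives. So the means under $\vecZ$ and under independent blocks differ by at most $4w\theta^2\cdot3\eta=12/\theta$.

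Since $\eta\le1/\theta$, the total is at most $2/\theta+2\eta+1/\theta^2+12/\theta\le17/\theta$.
\end{proof}

\section{Negative Results: How Long a Seed is Necessary?}

The optimality of the bounds in Table~\ref{tbl:results} follows from a folklore argument, which we include for completeness. Recall that every permutation program is regular.

\begin{proposition}
Let $d\ge2$, and suppose that $G:\zo^s\to[d]^n$ fools all permutation programs of width $2$ with error less than $1/3$. Then $s\ge\max\{\log n,\log d-1\}$. Likewise, if $G:\zo^s\to\zo^n$ is $\alpha$-unpredictable for width $2$ with $\alpha<1$, then $s\ge\log n$.
\end{proposition}

\begin{proof}
Suppose $2^s<n$. The outputs of $G$, reduced modulo $2$, do not span $\mathbb F_2^n$. So there is a nonempty $I\subseteq[n]$ such that $\sum_{i\in I}x_i$ is even for every output $x$. A permutation program of width $2$ tests this condition. A uniform input passes with probability at most $2/3$, because the parity of a uniform symbol has bias at most $1/3$. Moreover, when $d=2$, a program of width $2$ can predict the last bit indexed by $I$ with certainty.

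Now suppose $2^s\le d/2$. Consider the program that swaps its two states if $x_1$ occurs as a first symbol of $G$, ignores the other symbols, and accepts if it has swapped. It accepts every output of $G$, but at most half of all inputs.
\end{proof}

Two ranges remain open: errors below $1/\polylog(n)$, where we lose the factor $\mu(\eps)$, and widths of $\log n$ or more. Among polylogarithmic widths, the only obstacle is the length of the description of $h$. For $w,1/\eps\le\polylog(n)$, a function satisfying Lemma~\ref{lem:all} can instead be found by exhaustive search in space $\polylog(n)$. The same proofs then give seed length $O(\log n)$ over bits, but this procedure does not meet our definition of an explicit generator.

\appendix

\section{Proof of Lemma~\ref{lem:seed}}\label{app:seed}

We have $k=\Theta(\log\log n)$ and $T=\Theta(\log n/\log\log n)$. By the choice of $K$,
\[
wK^3\log w=O\bigl((\log n)^{1-\gamma/4}\log\log n\bigr)=O(T).
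\]
So $h$ takes $O(TL)$ bits, and the whole seed takes $b+O(TL\log(2L/k))$ bits. Put $a'=a(\eta)+(\log b)/\log\log n$. Since $K$, $w$, and $T$ are all $O(\log n)$, we have $L=O(a'\log\log n)$. The seed length is therefore
\[
b+O\bigl(a'\log(2a')\log n\bigr).
\]
If $b\le\log^2n$, then $a'\le3a(\eta)$. The same is true whenever $(\log b)/\log\log n\le2a(\eta)$, and in these cases the second term is $O(\mu(\eta)\log n)$. In the remaining case, $\log n\le\sqrt b$ and $a'\le2\log b$, so the second term is $O(b)$.

To compute one output symbol, write its position in base $K$ and descend the recursion tree. At each of the $T$ levels, overwrite the current seed with the appropriate block of $R^h_{s_{\ell-1}}$. By Theorem~\ref{thm:recycle}, this takes time polynomial, and space linear, in the seed length. \qed

\section{Proof of Lemma~\ref{lem:rules}}\label{app:rules}

For the first rule, apply \eqref{eq:expand} with $N_j=\wt W_j$. The hypothesis gives $|u_j\tr E_jv_j|\le\tau x_jy_j$. Since $D(\cdot,z)\le\|z\|^2$, it also gives $\|E_i\tr u_i\|\le\tau x_i$ and $\|E_jv_j\|\le\tau y_j$. Each $N_j$ has norm at most $1$. By \eqref{eq:sums}, the right side of \eqref{eq:expand} is at most $(\tau+K\tau^2)\Lambda$ in absolute value.

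For the second rule, let $P=W\tr W$. The matrix $(I-P)^2$ is positive semidefinite, so
\[
D(W\tr,Wv)=v\tr(P-P^2)v\le v\tr(I-P)v=D(W,v).
\]
Using $\wt W\approx_\tau W$ with the vectors $Wv$ and $v$, we get
\[
\|\wt Wv\|^2\ge\|Wv\|^2+2(Wv)\tr(\wt W-W)v\ge\|Wv\|^2-2\tau D(W,v).
\]
Hence $D(\wt W,v)\le(1+2\tau)D(W,v)$. The relation $\approx_\tau$ is preserved by transposition, so also $D(\wt W\tr,u)\le(1+2\tau)D(W\tr,u)$. It follows that
\[
|u\tr(\widehat W-\wt W)v|\le\kappa(1+2\tau)\sqrt{D(W\tr,u)\,D(W,v)},
\]
and adding the bound for $\wt W-W$ proves the rule. \qed

\end{document}
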